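\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Eigenvalue ratios and nonnegative Ricci curvature]{The Payne--P\'olya--Weinberger problem on\\ open manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest possible ratio between the $k$-th and the first Dirichlet eigenvalue of a bounded domain in a complete noncompact manifold with nonnegative Ricci curvature. In every dimension it equals $(2k-1)^2$, so the optimal Payne--P\'olya--Weinberger constant for this class is $9$. Equality occurs only for tubes in twisted cylinders. The same sharp bound holds for mixed Dirichlet--Neumann problems in unbounded convex sets. We also obtain a dimension-free universal inequality for all gaps between consecutive eigenvalues.
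\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with upper bounds for ratios of eigenvalues of the Laplacian which hold for all bounded domains of a given ambient space.

Let $M$ be a complete connected Riemannian manifold of dimension $N\geq2$, and let $\Omega\subset M$ be a bounded domain, that is, a bounded connected open set. No regularity of $\partial\Omega$ is assumed. We write $\lambda_1(\Omega)<\lambda_2(\Omega)\leq\dots$ for the eigenvalues of
\begin{equation}\label{dir}
\begin{cases}
-\Delta u=\lambda u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
defined by the min-max principle in $H^1_0(\Omega)$. For $M=\R^N$, the argument of Payne, P\'olya and Weinberger \cite{PPW} gives
\begin{equation}\label{ppw}
\lambda_{k+1}-\lambda_k\leq\frac4{Nk}\sum_{i=1}^k\lambda_i .
\end{equation}
They asked for the best upper bound for $\lambda_2/\lambda_1$, and Ashbaugh and Benguria found it.

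\begin{theoremA}[\cite{AB2}]
Among bounded domains of $\R^N$, balls maximize $\lambda_2/\lambda_1$.
\end{theoremA}

The corresponding problem on curved spaces has been solved in the hemisphere \cite{AB3} and in hyperbolic space \cite{BL}, where geodesic balls maximize $\lambda_2$ for given $\lambda_1$. Edelen \cite{E} treated variable curvature, assuming an upper bound for the sectional curvature as well as a lower bound for the Ricci curvature. Versions of \eqref{ppw} hold on every complete manifold \cite{CC,EHI}, but they contain the mean curvature of an isometric immersion into a Euclidean space. Other versions use distance or Busemann functions and need a two-sided bound for their Laplacian, see for instance \cite{CWX}. None of these results bounds $\lambda_2/\lambda_1$ in terms of a lower Ricci bound alone. For the nonzero eigenvalues of a \emph{closed} manifold with $\mathrm{Ric}\geq0$, dimension-free ratio bounds were proved by Funano and Shioya \cite{FS}, and Liu \cite{L} obtained the order $k^2$. Their proofs use the curvature of the whole space on which the eigenvalue problem is posed, while in \eqref{dir} the boundary is arbitrary.

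Here we solve the problem for noncompact manifolds with $\mathrm{Ric}\geq0$, where, as far as we know, the optimal constant had not been determined. Noncompactness is necessary, since the ratio $\lambda_2/\lambda_1$ of a closed manifold with a small ball removed is arbitrarily large. The extremal spaces turn out to be the following ones.

\begin{definition}
Let $Y$ be a closed connected manifold of dimension $N-1$ with $\mathrm{Ric}\geq0$, and let $\tau$ be an isometric involution of $Y$ without fixed points. The quotient of $Y\times\R$ by $(p,s)\mapsto(\tau p,-s)$ is a \emph{twisted cylinder}. The image $T_L$ of $Y\times(-L,L)$ is its \emph{tube} of radius $L$.
\end{definition}

The product of the flat open M\"obius band with a flat torus is an example in each dimension.

\begin{theorem}\label{main}
Let $M$ be complete, connected and noncompact, with $\mathrm{Ric}\geq0$. For every bounded domain $\Omega\subset M$ and every $k\geq2$,
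\begin{equation}\label{ratio}
\lambda_k(\Omega)\leq(2k-1)^2\,\lambda_1(\Omega).
\end{equation}
If equality holds for some $k\geq2$, then $M$ is a twisted cylinder and $\Omega$ coincides with a tube $T_L$ up to a set of zero capacity. Conversely, in any twisted cylinder and for any $k$, equality holds for $T_L$ when $L$ is large enough.
\end{theorem}

The proof applies also to mixed boundary conditions. Let $\Sigma\subset\R^N$ be an unbounded open convex set, for example a convex cone. Let $O\subset\R^N$ be bounded and open, and suppose that $\Omega=O\cap\Sigma$ is nonempty and connected. The \emph{mixed eigenvalues} of $\Omega$, still denoted by $\lambda_k(\Omega)$, are defined by the min-max principle in the closure of $C_c^\infty(O)|_\Sigma$ in $H^1(\Sigma)$. They correspond to a Neumann condition on $O\cap\partial\Sigma$ and a Dirichlet condition on the rest of $\partial\Omega$.

\begin{theorem}\label{mixed}
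The mixed eigenvalues satisfy \eqref{ratio}. The constant is optimal for all $N$ and $k$ in the class of unbounded convex sets.
\end{theorem}

Our last result is the analogue of \eqref{ppw}. It involves the de Gennes constant $\Theta_0=0.5901\ldots$, whose definition is recalled in Section \ref{sec5}.

\begin{theorem}\label{gap}
In the settings of Theorems \ref{main} and \ref{mixed}, for every $k\geq1$,
$$
\lambda_{k+1}-\lambda_k\leq\frac{4}{\Theta_0^2\,k}\sum_{i=1}^k\lambda_i .
$$
In particular $\lambda_{k+1}<12.5\,\lambda_k$.
\end{theorem}

We do not claim that Theorem \ref{gap} is sharp. Our results place the supremum of all ratios $\lambda_{k+1}/\lambda_k$ between $9$ and $12.5$, and we do not know whether it equals $9$.

To prove \eqref{ratio} we integrate the square of the first eigenfunction over the level sets of a Busemann function. The resulting density behaves like that of a one-dimensional Schr\"odinger operator with a nonnegative potential and a nondecreasing weight. Test functions are then obtained by multiplying a Pr\"ufer angle by $2k-1$. Comparing Pr\"ufer angles to bound eigenvalue ratios is an idea of Ashbaugh and Benguria \cite{AB1}, who proved $\lambda_k\leq k^2\lambda_1$ for nonnegative potentials on an interval; see \cite{HL} for other boundary conditions. The point here is that the weight, on whose growth there is no upper bound, also contributes with a favorable sign.

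In Section \ref{sec2} we carry out the reduction to one variable. Section \ref{sec3} contains the construction of the test functions and the proof of \eqref{ratio}. The extremal cases are identified in Section \ref{sec4}, and Theorem \ref{gap} is proved in Section \ref{sec5}.

\section{Integrals over the level sets of a Busemann function}\label{sec2}

We treat the two settings together. We denote by $\cH$ the space in which the eigenvalues are defined, and we extend its elements by zero to $M$ or to $\Sigma$. This space is stable under multiplication by locally Lipschitz functions, and $\lambda_1>0$. The geometry of the ambient space enters only through the next lemma.

\begin{lemma}\label{bus}
There is a $1$-Lipschitz function $b$ on the ambient space such that $|\nabla b|=1$ almost everywhere and
\begin{equation}\label{sub}
\int_\Omega\Big(\zeta'(b)f^2+2\zeta(b)f\,\langle\nabla f,\nabla b\rangle\Big)\leq0
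\end{equation}
for all $f\in\cH$ and all locally Lipschitz $\zeta:\R\to[0,\infty)$.
\end{lemma}

\begin{proof}
On $M$, choose a ray $\gamma$ and let $b(x)=\lim_{t\to\infty}\big(t-d(x,\gamma(t))\big)$. This function is $1$-Lipschitz. From every point there issues a ray along which $b$ increases with unit speed, so $|\nabla b|=1$ wherever $b$ is differentiable. Since $\mathrm{Ric}\geq0$, the function $b$ is subharmonic \cite{CG}. Thus $\int\langle\nabla b,\nabla\psi\rangle\leq0$ for every Lipschitz $\psi\geq0$ with bounded support.

On $\Sigma$, choose a unit vector $v$ with $\Sigma+sv\subset\Sigma$ for all $s>0$, and let $b(x)=\langle x,v\rangle$. The same inequality follows by differentiating $\int_\Sigma\psi(x+sv)\,dx\leq\int_\Sigma\psi\,dx$ at $s=0$.

In both cases we take $\psi=\zeta(b)f^2$ with $f$ smooth, and we conclude by density.
\end{proof}

If $u\in\cH$ is an eigenfunction with eigenvalue $\lambda$ and $g$ is locally Lipschitz on $\R$, testing the equation with $g(b)^2u$ gives
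\begin{equation}\label{gs}
\int_\Omega|\nabla(g(b)u)|^2=\int_\Omega\big(\lambda\, g(b)^2+g'(b)^2\big)u^2 .
\end{equation}

Until the end of Section \ref{sec3} we rescale the metric so that $\lambda_1=1$, and $u>0$ is a first eigenfunction. Put $a_0=\inf_\Omega b$ and $a_1=\sup_\Omega b$. For almost every $t\in\R$ define
$$
\rho(t)=\int_{\{b=t\}}u^2,\qquad
J(t)=-\int_{\{b=t\}}u\,\langle\nabla u,\nabla b\rangle,\qquad
e(t)=\int_{\{b=t\}}|\nabla u|^2,
$$
where the integrals are taken with respect to $(N-1)$-dimensional Hausdorff measure. By the coarea formula these functions belong to $L^1(\R)$. They vanish outside $[a_0,a_1]$. We write $D$ for the distributional derivative.

\begin{lemma}\label{system}
The function $J$ is absolutely continuous on $\R$, the function $\rho$ has bounded variation on $\R$, and
\begin{equation}\label{sys}
J'=\rho-e,\qquad D\rho=-2J\,dt+\mu
\end{equation}
for a finite measure $\mu\geq0$. Moreover $\rho$ is bounded away from zero on compact subsets of $(a_0,a_1)$.
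\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(\R)$. Testing the equation of $u$ with $\zeta(b)u$ gives $\int(\zeta e-\zeta'J)=\int\zeta\rho$, which is the first identity. For $\zeta\geq0$, inequality \eqref{sub} with $f=u$ reads $\int(\zeta'\rho-2\zeta J)\leq0$. Hence $D\rho+2J$ is a nonnegative distribution with compact support, and so it is a finite measure.

Let $[t_0,t_1]\subset(a_0,a_1)$. As $\Omega$ is connected, there is a smooth connected open set $G\Subset\Omega$ which meets both $\{b<t_0\}$ and $\{b>t_1\}$. By the relative isoperimetric inequality in $G$, the measure of $\{b=t\}\cap G$ has a positive lower bound for almost every $t\in[t_0,t_1]$. Since $\inf_Gu>0$, the last assertion follows.
\end{proof}

On $(a_0,a_1)$ we set
$$
y=\frac J\rho,\qquad V=\frac e\rho-y^2,\qquad \varphi=\arctan\big(\max\{y,0\}\big).
$$
Expanding the square, we see that
\begin{equation}\label{V}
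\rho(t)V(t)=\int_{\{b=t\}}|\nabla u+y(t)\,u\nabla b|^2\geq0 .
\end{equation}

We will use the chain rule for functions of bounded variation \cite[Theorem 3.96]{AFP} in the following form. Suppose that, for $t$ in an open interval, the points $(\rho(t\pm),J(t))$ lie in an open convex set on which $\Psi$ is of class $C^1$. Then by \eqref{sys}
\begin{equation}\label{chain}
D\big(\Psi(\rho,J)\big)=\rho\Big(-2y\,\Psi_\rho+(1-y^2-V)\Psi_J\Big)dt+\widehat{\Psi_\rho}\;\mu .
\end{equation}
Here $\widehat{\Psi_\rho}(t)$ is the mean value of $\Psi_\rho(\cdot,J(t))$ over $[\rho(t-),\rho(t+)]$, or its value if this interval is a point.

\begin{lemma}\label{angle}
The function $\varphi(t)-t$ is nonincreasing on $(a_0,a_1)$, and
\begin{equation}\label{ends}
\frac\pi2-(a_1-t)\leq\varphi(t)\leq t-a_0 .
\end{equation}
\end{lemma}

\begin{proof}
On the open set $\{J>0\}$ we apply \eqref{chain} to $\Psi=\arctan(J/\rho)$, for which $\Psi_\rho<0$. We get
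\begin{equation}\label{dphi}
D\varphi=\Big(1-\frac V{1+y^2}\Big)dt+\widehat{\Psi_\rho}\;\mu\leq dt .
\end{equation}
At the remaining points of $(a_0,a_1)$ the function $\varphi$ is continuous and equal to zero. As $\varphi\geq0$, the monotonicity follows.

It is now enough to prove that $\liminf_{t\downarrow a_0}\varphi=0$ and $\limsup_{t\uparrow a_1}\varphi=\pi/2$. Let $R(t)=\int_{a_0}^t\rho$. By \eqref{sys} we have $J\leq R$. If $y\geq c>0$ near $a_0$, then $R'\leq R/c$ there. Since $R(a_0)=0$, this forces $R=0$ near $a_0$, contradicting Lemma \ref{system}.

If $y\leq C$ on some interval $(a_1-\delta,a_1)$, then $D\rho\geq-2C\rho\,dt$ on $(a_1-\delta,\infty)$. So $\exp(2Ct)\rho(t)$ is nondecreasing there. This is impossible, because $\rho$ is positive before $a_1$ and zero after it.
\end{proof}

\section{The sharp bound for the ratios}\label{sec3}

Fix $k\geq2$ and set
$$
m=2k-1,\qquad\theta_0=0,\qquad\theta_j=\frac{(2j-1)\pi}{2m}\quad(1\leq j\leq k).
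$$
Thus $\theta_k=\pi/2$. Define a function $H$ by
$$
H(\tan\theta)=m\tan m\theta-\tan\theta,\qquad\theta\in[0,\pi/2)\setminus\{\theta_1,\dots,\theta_{k-1}\}.
$$

\begin{lemma}\label{trig}
At every $y>0$ where $H$ is defined,
$$
(1+y^2)H'-2yH=m^2-1+H^2,\qquad H'>0,\qquad yH'-H>0 .
$$
Furthermore $H(y)\to0$ as $y\to0$ and as $y\to\infty$.
\end{lemma}

\begin{proof}
Let $y=\tan\theta$. Then $z=m\tan m\theta=H+y$ satisfies $(1+y^2)\,dz/dy=m^2+z^2$, which is the identity. Next,
$$
H'=\frac{m^2\cos^2\theta}{\cos^2m\theta}-1,\qquad
yH'-H=\frac{m\,(m\sin2\theta-\sin2m\theta)}{2\cos^2m\theta}.
$$
We use the inequality $|\sin m\chi|<m\sin\chi$, valid for $0<\chi<\pi$. With $\chi=2\theta$ it shows that the second expression is positive. With $\chi=\pi/2-\theta$ it shows that the first is positive, because $m$ is odd and so $|\cos m\theta|=|\sin m\chi|$. For the latter $\chi$ we also have $H=m\cot m\chi-\cot\chi$, which tends to zero with $\chi$. The limit at $y=0$ is clear.
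\end{proof}

\begin{proposition}\label{test}
There are disjoint open intervals $I_1,\dots,I_k\subset(a_0,a_1)$ and functions $g_1,\dots,g_k\in H^1(a_0,a_1)$ such that $g_j>0$ on $I_j$, $g_j=0$ outside $I_j$, and
\begin{equation}\label{ray}
\int g_j'^2\rho\,dt\leq(m^2-1)\int g_j^2\rho\,dt .
\end{equation}
If the intervals cover $(a_0,a_1)$ up to a finite set and equality holds in \eqref{ray} for all $j$, then $a_1=a_0+\pi/2$, $y(t)=\tan(t-a_0)$ and $V=0$ almost everywhere.
\end{proposition}

\begin{proof}
\emph{Step I: the intervals.} By Lemma \ref{angle}, $\varphi(t-)\geq\varphi(t+)$, the function $\varphi(t-)$ is upper semicontinuous, and $\varphi(t+)$ is lower semicontinuous. Moreover $\varphi$ tends to $0$ at $a_0$ and to $\pi/2$ at $a_1$. Let $\beta_k=a_1$, and for $j<k$ let
$$
\beta_j=\min\{t:\varphi(t-)\geq\theta_j\}.
$$
Then $\varphi(\beta_j-)=\theta_j$ for all $j$, and $\beta_1<\dots<\beta_k$. Let $\alpha_1=a_0$, and for $j>1$ let
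$$
\alpha_j=\max\{t<\beta_j:\varphi(t+)\leq\theta_{j-1}\}.
$$
Put $I_j=(\alpha_j,\beta_j)$. For $t\in I_j$ both limits $\varphi(t\pm)$ belong to $(\theta_{j-1},\theta_j)$ if $j>1$, and to $[0,\theta_1)$ if $j=1$. In particular the intervals are disjoint. Lemma \ref{angle} also gives
\begin{equation}\label{two}
\theta_j-(\beta_j-t)\leq\varphi(t)\leq\theta_{j-1}+(t-\alpha_j)\qquad\text{on }I_j .
\end{equation}

\emph{Step II: the functions.} The function $h=H(\tan\varphi)$ is locally bounded on $I_j$. Choose $t_j\in I_j$ and define
$$
g_j(t)=\exp\Big(-\int_{t_j}^th\Big)\quad\text{for }t\in I_j,\qquad g_j=0\quad\text{elsewhere}.
$$
Let $j<k$. On $I_j$ we have $h=m\cot\big(m(\theta_j-\varphi)\big)-\tan\varphi$, so \eqref{two} yields $h\geq c/(\beta_j-t)$ near $\beta_j$, for some $c>0$. Hence $g_j\to0$ at $\beta_j$. Similarly, for $j>1$ we have $h\leq-c/(t-\alpha_j)$ near $\alpha_j$, and $g_j\to0$ at $\alpha_j$. At $\alpha_1=a_0$ and at $\beta_k=a_1$ we have $h\to0$ by Lemma \ref{trig}. So $g_j$ is bounded and continuous on $(a_0,a_1)$. Since $\rho$ is bounded, in all cases
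\begin{equation}\label{bdry}
\limsup_{t\downarrow\alpha_j}\rho hg_j^2\leq0\leq\liminf_{t\uparrow\beta_j}\rho hg_j^2 .
\end{equation}

\emph{Step III: the energy.} On $P_j=I_j\cap\{J>0\}$ we apply \eqref{chain} to $\Psi=\rho H(J/\rho)$. Here $\Psi_J=H'$ and $\Psi_\rho=H-yH'$. By Lemma \ref{trig},
$$
D(\rho h)=\rho\,(m^2-1+h^2)\,dt-\nu,\qquad
\nu:=\rho VH'(y)\,dt-\widehat{\Psi_\rho}\;\mu\geq0 .
$$
As $g_j'=-hg_j$, it follows that on $P_j$
$$
D(\rho hg_j^2)=\rho\big((m^2-1)g_j^2-g_j'^2\big)dt-g_j^2\,\nu .
$$
We integrate this over an exhaustion of each component of $P_j$ by compact intervals. At an endpoint of a component which lies inside $I_j$ we have $J=0$, so $\rho hg_j^2$ tends to zero there. At the other endpoints we use \eqref{bdry}. Since $g_j'=0$ almost everywhere on $I_j\setminus P_j$, summing over the components gives
\begin{equation}\label{def}
\int_{I_j}g_j'^2\rho\,dt+\int_{P_j}g_j^2\,d\nu\leq(m^2-1)\int_{P_j}g_j^2\rho\,dt .
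\end{equation}
This implies \eqref{ray}. It also shows that $g_j\in H^1(a_0,a_1)$, because $\rho$ is locally bounded away from zero and $g_j'$ is bounded near $a_0$ and $a_1$.

\emph{Step IV: equality.} If equality holds in \eqref{ray}, then \eqref{def} shows that $P_j$ has full measure in $I_j$ and that $\nu=0$ on $P_j$. The inequalities in Lemma \ref{trig} are strict, so $V=0$ almost everywhere on $P_j$ and $\mu(P_j)=0$. By \eqref{dphi}, $D\varphi=dt$ on $P_j$. Thus $\varphi$ increases on each component of $P_j$, and no component can end before $\beta_j$. Therefore $P_j=I_j$, and $\varphi=\theta_{j-1}+t-\alpha_j$ on $I_j$. If moreover the intervals cover $(a_0,a_1)$ up to a finite set, then $\alpha_{j+1}=\beta_j$ for all $j<k$. We obtain $\varphi=t-a_0$, and so $a_1-a_0=\pi/2$.
\end{proof}

\begin{proof}[Proof of \eqref{ratio} in Theorems \ref{main} and \ref{mixed}]
Since $\rho$ is bounded, \eqref{gs} shows that $g\mapsto g(b)u$ extends to a bounded map from $H^1(a_0,a_1)$ to $\cH$, for which \eqref{gs} remains valid. Hence the functions $f_j=g_j(b)u$ belong to $\cH$. They are nonzero, they live on the disjoint sets $\{b\in I_j\}$, and
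\begin{equation}\label{fj}
\int_\Omega|\nabla f_j|^2=\int(g_j^2+g_j'^2)\rho\,dt\leq m^2\int_\Omega f_j^2 .
\end{equation}
The Rayleigh quotient is therefore at most $m^2$ on their $k$-dimensional span. This gives $\lambda_k\leq m^2=(2k-1)^2\lambda_1$.
\end{proof}

\section{Extremal manifolds and domains}\label{sec4}

We begin with the examples. The eigenfunctions of a tube $T_L$ are the Dirichlet eigenfunctions of $Y\times(-L,L)$ which are invariant under $(p,s)\mapsto(\tau p,-s)$. Let $\kappa>0$ be the first nonzero eigenvalue of $Y$. By separation of variables, the eigenfunctions with eigenvalue at most $\kappa$ depend only on $s$, and invariance forces them to be even. Hence
$$
\lambda_j(T_L)=\frac{(2j-1)^2\pi^2}{4L^2}\quad(1\leq j\leq k),\qquad\text{provided }\ \frac{(2k-1)^2\pi^2}{4L^2}\leq\kappa .
$$
This proves the last assertion of Theorem \ref{main}.

Let now $\omega\subset\R^{N-1}$ be bounded, open and convex, and let $\Sigma=\omega\times(0,\infty)$. The same formula gives the mixed eigenvalues of $\omega\times(0,L)$ with the Dirichlet condition on $\omega\times\{L\}$, where $\kappa$ is the first nonzero Neumann eigenvalue of $\omega$. This completes the proof of Theorem \ref{mixed}.

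For the converse we need the following splitting theorem of Kasue \cite{K}, see also \cite{CK}: \emph{a complete connected noncompact manifold $W$ with $\mathrm{Ric}\geq0$, whose boundary is nonempty, compact and totally geodesic, is isometric to $\partial W\times[0,\infty)$.}

\begin{proof}[Proof of the rigidity statement in Theorem \ref{main}]
Suppose that $\lambda_1=1$ and $\lambda_k=m^2$. We keep the notation of the previous sections, and add a constant to $b$ so that $a_0=0$.

\emph{Step I: the eigenfunction.} Some nonzero combination $f=\sum c_jf_j$ is orthogonal to the first $k-1$ eigenfunctions. Its Rayleigh quotient is at most $\lambda_k$, so $f$ is an eigenfunction with eigenvalue $m^2$. By unique continuation it does not vanish on any open subset of $\Omega$. Hence all $c_j$ are nonzero, the intervals $I_j$ cover $(a_0,a_1)$ up to a finite set, and equality holds in \eqref{fj} for each $j$. Proposition \ref{test} and \eqref{V} give $a_1=\pi/2$ and
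$$
\nabla u=-u\tan b\;\nabla b\qquad\text{almost everywhere in }\Omega .
$$
The function $b$ has no local maximum, so $b<\pi/2$ in $\Omega$. After multiplying $u$ by a constant we get $u=\cos b$ in $\Omega$.

Let $U$ be the component of $\{b<\pi/2\}$ which contains $\Omega$. On $U$, the function $u/\cos(\max\{b,0\})$ belongs to $H^1_{\rm loc}$ and is the characteristic function of $\Omega$. It is therefore constant almost everywhere, and $\Omega$ has full measure in $U$. Thus $U$ is bounded, $b\geq0$ on $U$, and $u=\cos b$ almost everywhere in $U$. The quasicontinuous representative of $u$ vanishes quasi-everywhere outside $\Omega$, so $U\setminus\Omega$ has zero capacity. Then $H^1_0(U)=H^1_0(\Omega)$, and $u=\cos b$ is a smooth solution of $-\Delta u=u$ in $U$.

\emph{Step II: the geometry of $U$.} We have $|\nabla u|^2+u^2=1$ in $U$. The critical set $Z$ of $u$ is $U\cap\{b=0\}$, and it has measure zero. It is compact and nonempty because $u$ tends to zero at $\partial U$. Differentiating the last identity and using Bochner's formula, we find
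$$
\nabla^2u\,(\nabla u)=-u\nabla u,\qquad|\nabla^2u|^2+\mathrm{Ric}(\nabla u,\nabla u)=u^2 .
$$
It follows that $\nabla^2u=-u\,db\otimes db$ on $U\setminus Z$, that is, $\nabla^2b=0$ there.

The smooth tensor $-\nabla^2u/u$ is thus a parallel projection of rank one on a dense open subset of $U$, and hence on all of $U$. Its range contains $\nabla u$. Near a point of $Z$ we can write it as $ds\otimes ds$, where $s$ has parallel unit gradient and vanishes at that point. Then $u$ is a function of $s$, and the equation gives $u=\cos s$ and $b=|s|$. So $Z$ is a compact totally geodesic hypersurface.

The integral curve of $-\nabla b$ through $x\in U\setminus Z$ reaches $Z$ orthogonally at time $b(x)$. Conversely, each geodesic leaving $Z$ orthogonally is an integral curve of $\nabla b$ in $U$ until time $\pi/2$. Since $\nabla b$ is parallel, the normal exponential map is an isometry onto $U$ from the set of normal vectors of length less than $\pi/2$, endowed with the locally product metric. In particular $Z$ is connected.

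\emph{Step III: the geometry of $M$.} Let $W$ be a component of the complement of $U\cap\{b<\pi/4\}$. Its boundary is nonempty, compact and totally geodesic. It is noncompact, since it contains a ray issuing from $\partial W$ along which $b$ increases. By the splitting theorem, $W$ is a half-cylinder. Therefore $M$ is isometric to the whole normal bundle of $Z$.

If this bundle were trivial, then $M=Z\times\R$. Every Busemann function would then be affine in the second variable, whereas $b$ has a local minimum on $Z$. So the unit normal bundle $Y$ of $Z$ is connected. With $\tau$ the map which reverses normal vectors, $M$ is the twisted cylinder defined by $(Y,\tau)$, and $U=T_{\pi/2}$.
\end{proof}

\section{A universal inequality for consecutive eigenvalues}\label{sec5}

The de Gennes constant $\Theta_0$ is the minimum, over $\xi\in\R$, of the lowest eigenvalue of $-d^2/dt^2+t^2$ on $(-\xi,\infty)$ with a Neumann condition at $-\xi$. The minimum is attained at $\xi_0=\sqrt{\Theta_0}$, see \cite[Section 3.2]{FH}, and $\Theta_0>0.59$, see \cite{BN}. This constant appears in the following one-sided uncertainty principle.

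\begin{lemma}\label{unc}
For all $f\in\cH$, $c\in\R$ and $B>0$,
$$
\int_\Omega|\nabla f|^2+B^2\int_\Omega(b-c)^2f^2\geq\Theta_0B\int_\Omega f^2 .
$$
\end{lemma}

\begin{proof}
Let $w>0$ be the ground state on $[-\xi_0,\infty)$, so that $w''=(t^2-\Theta_0)w$ and $w'(-\xi_0)=0$. It is concave on $[-\xi_0,\xi_0]$, and it is convex and square integrable on $[\xi_0,\infty)$. Hence $w'\leq0$. Let $\eta=-w'/w$ for $t\geq-\xi_0$ and $\eta=0$ for $t<-\xi_0$. Then $\eta$ is nonnegative and locally Lipschitz, and $\eta'-\eta^2\geq\Theta_0-t^2$ almost everywhere on $\R$.

The function $\zeta(t)=\sqrt B\,\eta(\sqrt B(t-c))$ therefore satisfies $\zeta'-\zeta^2\geq\Theta_0B-B^2(t-c)^2$. By \eqref{sub},
$$
0\leq\int_\Omega|\nabla f+\zeta(b)f\nabla b|^2\leq\int_\Omega|\nabla f|^2-\int_\Omega\big(\zeta'(b)-\zeta(b)^2\big)f^2,
$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
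We may assume that $d=\lambda_{k+1}-\lambda_k>0$. Let $u_1,\dots,u_k$ be orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_k$, and let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto their span. As in \cite{PPW}, we use the test functions
$$
\psi_i=(1-\Pi)(bu_i)=bu_i-\sum_{j=1}^ka_{ij}u_j,\qquad a_{ij}=\int_\Omega bu_iu_j .
$$
The min-max principle and \eqref{gs}, with $g(t)=t$, give
$$
d\int_\Omega\psi_i^2\leq\int_\Omega\big(|\nabla\psi_i|^2-\lambda_i\psi_i^2\big)=1-\sum_{j=1}^k(\lambda_j-\lambda_i)a_{ij}^2 .
$$
We sum over $i$. Since $a_{ij}=a_{ji}$, we obtain $\sum_i\int_\Omega\psi_i^2\leq k/d$.

Choose now an orthonormal basis $v_1,\dots,v_k$ of the range of $\Pi$ which diagonalizes the symmetric matrix $(a_{ij})$, so that $\Pi(bv_i)=c_iv_i$. The trace of a quadratic form does not depend on the orthonormal basis, and so
$$
\sum_{i=1}^k\int_\Omega(b-c_i)^2v_i^2=\sum_{i=1}^k\int_\Omega\psi_i^2\leq\frac kd,\qquad
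\sum_{i=1}^k\int_\Omega|\nabla v_i|^2=\sum_{i=1}^k\lambda_i .
$$
Applying Lemma \ref{unc} to each $v_i$, with $c=c_i$, and summing, we find
$$
\sum_{i=1}^k\lambda_i+\frac{B^2k}d\geq\Theta_0Bk .
$$
The choice $B=\Theta_0d/2$ gives the first claim. The second follows from $1+4/0.59^2<12.5$.
\end{proof}

\end{document}
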